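\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}
\newcommand{\thmtitle}{}
\swapnumbers
\newtheorem{thminner}{\thmtitle}[section]
\newenvironment{thm}[1]{\renewcommand{\thmtitle}{#1}\begin{thminner}}{\end{thminner}}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}
\newcommand{\qeds}{\qed\medskip}

\begin{document}

\title{Harmonic homotopy equivalences can fold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Schoen--Yau univalentness theorem fails in every dimension $n\ge3$, even if one asks only for connected fibers.
It fails for almost constant curvature, and it fails for a $C^0$-open dense set of pairs of negatively curved metrics on any closed manifold that carries them.
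\end{abstract}

\section{Introduction}

Let us say that a smooth map between connected $n$-dimensional manifolds \emph{folds} if the Jacobian of its lift to the universal covers takes both signs.
A continuous surjection with connected fibers is called \emph{monotone}.
Among maps between closed manifolds, monotonicity survives uniform limits \cite{whyburn}; in particular, limits of homeomorphisms are monotone.

\textit{If a homotopy equivalence between closed manifolds folds, then it is not monotone.}
Indeed, its lift is a proper map with the same fibers.
A point with nonzero Jacobian is isolated in its fiber, and if it is the whole fiber, then the sign of the Jacobian equals the degree.

A homotopy equivalence between closed negatively curved manifolds is homotopic to exactly one harmonic map \cite{ES,hartman}.
For surfaces this map is a diffeomorphism, as shown by Richard Schoen and Shing Tung Yau \cite{SY} and by Joseph Sampson \cite{sampson}.
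Ernst Kuwert \cite{kuwert} found that conical points in the target can destroy injectivity.
Anton Petrunin and Stephan Stadler \cite{PS} proved, for maps between discs, that monotonicity persists for singular targets, and that it needs nothing but the maximum principle.

Blaine Lawson and Yau conjectured that a harmonic homotopy equivalence between closed negatively curved manifolds is a diffeomorphism in any dimension.
Thomas Farrell and Lowell Jones \cite{FJ} disproved this by means of manifolds that are not diffeomorphic.
Yau also asked whether the harmonic map is univalent if it is homotopic to a diffeomorphism \cite[Problem 111]{yau}.
Farrell, Pedro Ontaneda and Madabusi Raghunathan \cite{FOR} gave counterexamples in dimensions $n\ge6$, with almost constant curvature.

These examples come from exotic smooth and PL structures.
To our knowledge, they leave two questions open.
Does univalentness hold in dimensions $3$, $4$ and $5$?
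Is a harmonic homotopy equivalence, in any dimension, at least cellular, or a limit of homeomorphisms?
The second property would suffice for an analytic proof of topological rigidity; see \cite{FO,FJO}.
We answer both questions in the negative.

\begin{thm}{Model theorem}\label{model}
For any $n\ge3$ there is a harmonic quasi-isometry $\HH^n\to\HH^n$ that folds.
\end{thm}

Every quasi-isometry of $\HH^n$ lies at bounded distance from a unique harmonic map \cite{M3,M2,LM,BH}.
For $n=2$ this map is a diffeomorphism; this is Schoen's conjecture, proved by Vladimir Markovic \cite{M2}.
A Euclidean relative of the model theorem is due to Richard Laugesen \cite{laugesen}: for $n\ge 3$ the Poisson extension of a homeomorphism of $\mathbb{S}^{n-1}$ need not be injective.

\begin{thm}{Pinching theorem}\label{pinching}
For any $n\ge3$ and $\eps\in(0,1)$ there is $R_0$ with the following property.
Suppose a closed hyperbolic $n$-manifold $(M,g_0)$ contains an embedded ball of radius $R_0$.
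Then there are metrics $g$ and $h$ on $M$, with sectional curvature in $(-1-\eps,-1+\eps)$, such that both harmonic maps
\[(M,g)\to(M,g_0)\qquad\text{and}\qquad(M,g_0)\to(M,h)\]
homotopic to the identity fold.
\end{thm}

By residual finiteness, the theorem applies to a finite cover of any closed hyperbolic manifold of dimension at least $3$.
If we give up the lower curvature bound, then no cover is needed, and the failure becomes typical.

\begin{thm}{Density theorem}\label{density}
Let $(M,g)$ and $(N,h)$ be closed negatively curved manifolds of dimension $n\ge3$; fix a homotopy equivalence $M\to N$.
Then there are negatively curved metrics $g'$ and $h'$, arbitrarily $C^0$-close to $g$ and $h$, such that the harmonic map $(M,g')\to(N,h')$ in the given homotopy class folds.

Moreover, the pairs with a nonmonotone harmonic map form a $C^0$-open dense subset of the space of pairs of negatively curved metrics.
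\end{thm}

All metrics in these theorems are smooth.
The proofs share one idea.
We drive the harmonic map close to a map of rank $n-1$ that is invariant under a reflection.
The remaining component is then governed by a lower-order interaction of the other components, and so it inherits the symmetry.
A map that is invariant under a reflection and has full rank somewhere has to fold.

\section{Almost harmonic maps}

We denote by $\tau(f)$ the tension field of $f$, and by $C$ constants that may change from line to line.
Two standard facts will be used repeatedly.

The \emph{Omori--Yau maximum principle} \cite{yau-max} concerns a $C^2$-function $w$, bounded above, on a complete manifold with Ricci curvature bounded below.
It provides a sequence of points along which $w\to\sup w$ and $\limsup\Delta w\le0$.

\emph{Cheng's estimate} \cite{cheng} concerns a harmonic map $f$ from a ball $B=B(x,r)$ with Ricci curvature at least $-K/r^2$ to a complete simply connected manifold of nonpositive curvature.
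It states that
\[|df|(x)\le C(n,K)\cdot\diam f(B)/r.\]
By elliptic regularity, a locally bounded sequence of such maps has a subsequence that converges smoothly wherever the two metrics do.

Let us call a map $E$ \emph{almost harmonic} if at every point $|\tau(E)|\le\frac1{16}$ and the two largest singular values of $dE$ are at least $\frac12$.
The following estimate is of a well-known type; compare \cite{JK,HW,M3}.

\begin{thm}{Proposition}\label{near}
Let $X$ be complete with bounded curvature, and let $Y$ be complete and simply connected with curvature at most $-\frac14$.
Suppose a harmonic map $F\colon X\to Y$ lies at bounded distance from an almost harmonic map $E$.
Then this distance is less than $3$.
If $E$ is harmonic, then $F=E$.
\end{thm}

\parit{Proof.}
Let $\rho(x)$ be the distance from $F(x)$ to $E(x)$.
At a pair of points of $Y$ at distance $\rho>0$, the second variation formula bounds the Hessian of the distance on a vector $(v,w)$ from below by
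\[\tfrac12\cdot\tanh\tfrac\rho4\cdot(|v^\perp|^2+|w^\perp|^2);\]
here $\perp$ denotes the part normal to the connecting geodesic.
For an orthonormal frame $e_i$ we have $\sum|(dE\,e_i)^\perp|^2\ge\frac14$.
Therefore
\[\Delta\rho\ge\tfrac18\cdot\tanh\tfrac\rho4-|\tau(E)|\]
wherever $\rho>0$.
By the maximum principle, $\tanh(\frac14\sup\rho)\le8\sup|\tau(E)|$, and both statements follow.
\qeds

\section{Hyperbolic space}\label{sec:model}

Set $k=n-1\ge2$.
We regard $\HH^n$ as $\RR^k\times\RR$ with the metric $g_0=dr^2+e^{2r}|dx|^2$, so that $\Delta=\partial_r^2+k\partial_r+e^{-2r}\Delta_x$.
In the natural orthonormal frame, a map $F=(X,R)\colon\HH^n\to\HH^n$ has tension
\begin{equation}\label{tension}
\tau(F)=\bigl(\,e^R(\Delta X+2\langle\nabla R,\nabla X\rangle),\ \ \Delta R-e^{2R}|\nabla X|^2\,\bigr).
\end{equation}

Fix a smooth compactly supported function $\chi$ on $\RR^k$ with $\chi(0)=1$.
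Fix also a smooth function $\eta\colon\RR\to[0,1]$ that equals $0$ for $r\le0$ and $1$ for $r\ge1$.
Set $c=\sqrt{k/(k-1)}$.
For small $s$, $t$ and $\delta\ge0$, consider the following maps $\RR^k\to\RR^k$:
\begin{align*}
L(x)&=(cx_1,\dots,cx_{k-1},\delta x_k),\\
S_s(x)&=x+s\cdot\chi(\delta x)\cdot\cos x_k\cdot e_1,\\
T_t(x)&=x+t\cdot\chi(\delta x)\cdot\cos(x_1/c)\cdot e_k.
\end{align*}
Define $E\colon\HH^n\to\HH^n$ by
\[E(x,r)=(\Phi(x,r),r),\qquad \Phi(x,r)=T_{\eta(r)t}\circ L\circ S_{\eta(r)s}(x).\]
If $\delta>0$, then $E$ is a bi-Lipschitz diffeomorphism of $\HH^n$, and $\Phi(x,r)=L(x)$ for $x$ outside a compact set.

\begin{thm}{Claim}\label{exist}
If $s$, $t$ and $\delta$ are small, then $E$ is almost harmonic, $|\tau(E)|\le\frac1{32}$, and there is exactly one harmonic map $F$ at bounded distance from $E$.
It has the form
\[F=(\Phi+e^{-r}U,\ r+V).\]
For $\delta=0$, the pair $(U,V)\in C^{2,1/2}(\HH^n)$ depends smoothly on $(s,t)$.
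\end{thm}

Here the H\"older spaces consist of functions with uniformly bounded norms on unit balls.

\parit{Proof.}
Substitute this form in (\ref{tension}).
The map $\Phi$ enters only through the data $(e^r\nabla\Phi,\,e^r\Delta\Phi)$.
The tension, as an element of $C^{0,1/2}$, is a smooth function of these data in $C^{0,1/2}$ and of $(U,V)\in C^{2,1/2}$.

The difference $\Phi-L$ vanishes for $r\le0$ and does not depend on $r$ for $r\ge1$.
Each of its Euclidean derivatives is $O(|s|+|t|)$.
Hence the data differ by $O(|s|+|t|+\delta)$ from those of the map
\[F_0(x,r)=(cx_1,\dots,cx_{k-1},0,r).\]
For $\delta=0$ they depend smoothly on $(s,t)$.

The map $F_0$ is harmonic since $(k-1)c^2=k$, and two of its singular values are at least $1$.
The derivative of the tension in $(U,V)$ at $F_0$ is the Jacobi operator $\mathcal L$.
For a vector field $W$ along $F_0$ we have
\[\tfrac12\Delta|W|^2\ge\langle\mathcal LW,W\rangle+\sum|W\wedge dF_0\,e_i|^2\ge\langle\mathcal LW,W\rangle+|W|^2.\]
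Therefore $\sup|W|\le\sup|\mathcal LW|$ for bounded fields on $\HH^n$, and also for fields on a ball that vanish on its boundary.
By exhaustion and Schauder estimates, $\mathcal L\colon C^{2,1/2}\to C^{0,1/2}$ is invertible.

The implicit function theorem now provides $F$, with small $(U,V)$.
Both $E$ and $F$ are almost harmonic, and uniqueness follows from \ref{near}.
\qeds

\begin{thm}{Claim}\label{degenerate}
For $\delta=0$ there are arbitrarily small $s$ and $t$ such that $F$ folds.
\end{thm}

\parit{Proof.}
For $r\ge1$ we have
\[\Phi=\bigl(c(x_1+s\cos x_k),\,cx_2,\dots,cx_{k-1},\,t\cos(x_1+s\cos x_k)\bigr).\]
By uniqueness, $F=(X,R)$ has all the symmetries of $E$.
In particular, $F$ is even in $x_k$, so its Jacobian $J$ in the coordinates $(x,r)$ is odd in $x_k$.
It remains to show that $\partial_s\partial_tJ$ does not vanish identically at $s=t=0$.

Consider the operator $D=\Delta+2\partial_r$.
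Since $D(e^{-r}v)=e^{-r}(\Delta v-(k+1)v)$, the maximum principle gives
\begin{equation}\label{unique}
Dw=0\quad\text{and}\quad|w|\le Ce^{-r}\qquad\Longrightarrow\qquad w=0.
\end{equation}

Let $t=0$, and denote by a dot the derivative in $s$ at $s=0$.
By symmetry, $X_k=0$, and the functions $R$ and $X_i-cx_i$ for $i<k$ do not depend on $x_1,\dots,x_{k-1}$.
The second component of (\ref{tension}) gives $\Delta\dot R=2k\dot R$.
Since $\dot R$ is bounded, it vanishes.
The first component now gives $D\dot X=0$, while $\dot X-\dot\Phi=O(e^{-r})$.

By (\ref{unique}), $\dot X_i=0$ for $i>1$.
For the same reason $\dot X_1$ is $2\pi$-periodic in $x_k$ and coincides with one of its Fourier components:
\[\dot X_1=c\cdot j(r)\cdot\cos x_k,\]
where $j''+(k+2)j'=e^{-2r}j$ and $j-\eta=O(e^{-r})$.
Note that $j$ is not constant.

Set $w=\partial_tX_k|_{t=0}$.
It solves $\Delta w+2\langle\nabla R,\nabla w\rangle=0$.
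By (\ref{unique}), $w=j(r)\cos x_1$ at $s=0$.
Since $\dot R=0$, we also have $D\dot w=0$.

At $t=0$, the derivative $\partial_tJ$ is the Jacobian of $(X_1,\dots,X_{k-1},w,R)$.
Hence, at $s=t=0$,
\[\partial_s\partial_tJ=c^{k-1}\cdot\bigl(\partial_k\dot w-j^2\sin x_1\sin x_k\bigr).\]
The operator $D$ annihilates $\partial_k\dot w$, $j\sin x_1$ and $j\sin x_k$.
Since $k\ne1$, we get
\[D(\partial_s\partial_tJ)=-2c^{k-1}\cdot(j')^2\cdot\sin x_1\cdot\sin x_k\not\equiv0.\]
\qeds

\parit{Proof of the model theorem.}
Fix small $s$ and $t$ as in \ref{degenerate}, and let $\delta\to0$.
The maps $E$ converge on compact sets, and the maps $F$ stay within distance $3$ from them.
By Cheng's estimate and uniqueness, the maps $F$ converge smoothly on compact sets to the map in \ref{degenerate}.
So $F$ folds for small $\delta>0$.
It is a quasi-isometry since $E$ is.
\qeds

\section{Pinched metrics}

We insert the model in a closed manifold by a slow interpolation of metrics, in the manner of Farrell and Jones \cite{FJ}.

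\parit{Proof of the pinching theorem.}
Fix $E$ and $F$ from the last proof, with $\delta>0$, and set $\varphi=T_t\circ L\circ S_s$.
Outside a compact set we have
\[E^*g_0=dr^2+e^{2r}G(x),\]
where $G=\varphi^*|dx|^2$ for $r\ge1$, and $G=L^*|dx|^2$ otherwise.
The second component of $\tau(E)$ equals $k-\tr G$ there, so $|k-\tr G|\le\frac1{32}$.

Choose a smooth function $\beta\colon\RR\to[0,1]$ that equals $1$ on $[-1,1]$ and has support in $(-2,2)$.
For an integer $i$, set
\[\theta_i(x,r)=\beta(r/i)\cdot\beta(e^{-3i}|x|).\]
These functions have compact support, and all their $g_0$-covariant derivatives tend to zero uniformly.
They equal $1$ on the boxes $\Omega_i=\{|r|<i,\ |x|<e^{3i}\}$, which exhaust $\HH^n$.
Define metrics $h_i$ and $g_i$ by
\begin{align*}
h_i&=\theta_i\cdot E^*g_0+(1-\theta_i)\cdot g_0,\\
g_i^{-1}&=\theta_i\cdot(E_*g_0)^{-1}+(1-\theta_i)\cdot g_0^{-1}.
\end{align*}

Let us show that \textit{the curvatures of $h_i$ and $g_i$ tend to $-1$ uniformly, and the identity maps from $g_0$ to $h_i$ and from $g_i$ to $g_0$ are almost harmonic for large $i$.}

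On $\Omega_i$ both metrics are hyperbolic, and both identity maps agree with $E$ up to isometries.
Take any points $(x_i,r_i)\notin\Omega_i$, and pull $h_i$ back by the $g_0$-isometry
\[(x,r)\mapsto(x_i+e^{-r_i}x,\ r_i+r).\]
Recall that $\varphi=L$ outside a compact set.
So either $r_i\to+\infty$ along a subsequence, or $G$ is constant on larger and larger balls around $(x_i,r_i)$.
In both cases a subsequence of the pulled back metrics converges smoothly on compact sets to $dr^2+e^{2r}G_\infty$.
Here $G_\infty$ is a constant form, a convex combination of $|dx|^2$ and a value of $G$.

The limit metric is hyperbolic.
The identity map from $g_0$ to it has tension of norm $|k-\tr G_\infty|\le\frac1{32}$.
One of its singular values is $1$, and another is at least $\sqrt{\tr G_\infty/k}>\frac12$.
This proves the statement for $h_i$.

For $g_i$ the limits again have the form $dr^2+e^{2r}G_\infty$.
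This time $\tr G_\infty^{-1}$ is a convex combination of $k$ and a value of $\tr G$, and the identity map to $g_0$ has tension of norm $|k-\tr G_\infty^{-1}|$.
The same argument applies.

Now let $M_i$ be any closed hyperbolic manifold with an embedded ball large enough to contain the support of $\theta_i$.
Transplant $h_i$ to $M_i$, and let $f_i\colon(M_i,g_0)\to(M_i,h_i)$ be the harmonic map homotopic to the identity.
Since $M_i$ is compact, a lift $\tilde f_i$ lies at bounded distance from the identity.
By \ref{near}, this distance is less than $3$.

Therefore, on any compact subset of $\HH^n$, the maps $E\circ\tilde f_i$ are defined for large $i$, are harmonic for the hyperbolic metrics, and lie within distance $3$ from $E$.
By Cheng's estimate and the uniqueness in \ref{exist}, they converge smoothly to $F$.
Hence $f_i$ folds for large $i$.
For the metrics $g_i$ argue in the same way with $\tilde f_i\circ E$.

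Since the manifolds $M_i$ were arbitrary, one large value of $i$ works for all of them; it determines $R_0$.
\qeds

\section{Conical points}

From now on $(M,g)$ and $(N,h)$ are as in the density theorem, and all maps $M\to N$ belong to the given homotopy class.
This section is independent of the previous two.

\begin{thm}{Stability lemma}\label{stable}
Consider smooth pairs of metrics in a sufficiently small $C^0$-neighborhood of $(g,h)$, with negatively curved target.
Their harmonic maps form a bounded set in $W^{1,2}$ and in $C^{0,3/4}$.

Suppose $(g_i,h_i)$ are such pairs, $g_i$ converges almost everywhere to a metric that is smooth away from one point, and $h_i$ converges uniformly to a smooth negatively curved metric.
Then the harmonic maps converge uniformly, and their limit depends only on the limit metrics.
\end{thm}

\parit{Proof.}
Let the neighborhood have size $\eps_0$, and let $f'$ be one of the harmonic maps.
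It minimizes its own energy, which gives the bound in $W^{1,2}$.

Denote by $\mathcal E_r$ the $(g,h)$-energy on a small ball $B_r\subset M$.
Lift $f'|_{B_r}$ to the universal cover, and let $w$ be the $(g,h)$-harmonic map with the same boundary values \cite{hamilton}.
Then $\mathcal E_r(w)\le\mathcal E_r(f')\le(1+C\eps_0)\cdot\mathcal E_r(w)$.
The differential of the midpoint map of $f'$ and $w$ has norm at most $\frac12(|df'|+|dw|)$.
Comparing this map with $w$, we get
\[\int_{B_r}(|df'|-|dw|)^2\le2\cdot(\mathcal E_r(f')-\mathcal E_r(w))\le C\eps_0\cdot\mathcal E_r(f').\]
By Bochner's formula, $|dw|^2\le Cr^{-n}\mathcal E_r(w)$ on $B_{r/2}$.
Hence $\mathcal E_{\theta r}(f')\le C(\theta^n+\eps_0)\cdot\mathcal E_r(f')$ for $\theta<\frac12$.
Choose $\theta$ and $\eps_0$ so that this factor is at most $\theta^{n-1/2}$.
Morrey's lemma then gives the H\"older bound.

By lower semicontinuity of energy, any partial limit minimizes the limit energy among continuous $W^{1,2}$-maps in the homotopy class.
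In particular, it is smooth and harmonic away from the exceptional point.
Uniqueness follows by Hartman's argument \cite{hartman}.
Namely, the energy is constant along the geodesic homotopy between two minimizers.
By the second variation formula, either they coincide, or they have rank at most $1$ away from the exceptional point.
The latter is impossible, since a homotopy equivalence of closed manifolds is onto.
\qeds

\parbf{Perturbations.}
If $|d\psi|<1$, then $h-d\psi^2$ is the metric of the graph of $\psi$ in the Lorentzian product $N\times\RR$.
Its Christoffel symbols and curvature are given by
\begin{align}
\Gamma'&=\Gamma-\frac{\nabla\psi\otimes\Hess\psi}{1-|d\psi|^2},\label{christoffel}\\
\mathrm{Rm}'(v,w,w,v)&=\mathrm{Rm}(v,w,w,v)-\frac{\Hess\psi(v,v)\Hess\psi(w,w)-\Hess\psi(v,w)^2}{1-|d\psi|^2}.\label{gauss}
\end{align}
So negative curvature is preserved where $\psi$ is convex, and also where $\psi$ is $C^2$-small.

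\parbf{A cone.}
Write points of $\RR^n$ as $x=(x',x_n)$, and set $\omega=x'/|x'|$.
The line $x'=0$ will be called the \emph{axis}.
For small positive $\xi$ and $t$, set
\[\ell(x)=\sqrt{|x|^2-\xi x_n^2},\qquad g_c=|dx|^2-t\cdot d\ell^2.\]
The space $(\RR^n,g_c)$ is a metric cone, with distance $\sqrt{|x|^2-t\ell^2}$ from the tip.
Its link is a sphere whose metric depends smoothly on $t$ and is round for $t=0$.

Harmonic functions on the cone expand in homogeneous ones.
The \emph{degrees} of the latter are the numbers $a\ge0$ such that $a(a+n-2)$ is an eigenvalue of the link.

\begin{thm}{Claim}\label{cone}
One can fix $\xi$ so that the following holds for all small $t>0$.

(i) The homogeneous harmonic functions with degrees in $(0,\frac74)$ are spanned by functions $u_1,\dots,u_n$, and $u_i\to x_i$ smoothly away from the tip as $t\to0$.
The functions $u_1,\dots,u_{n-1}$ have degree $a<1$, and $u_n$ has degree $b>a$.

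(ii) The map $u=(u_1,\dots,u_{n-1})$ equals $U\cdot\omega$, where $U$ depends only on $|x'|$ and $|x_n|$ and is positive off the axis.
The function $\kappa=|x'|\cdot|\nabla U|_{g_c}/U$ is not constant.
\end{thm}

\parit{Proof.}
On the round sphere, the eigenvalue $n-1$ is simple among functions that are odd in $x_i$ and even in the other coordinates.
So it continues smoothly in $t$, together with its eigenfunction.
This gives a function $u_i$ of degree $a_i$; all other positive degrees exceed $\frac74$.
By symmetry, $a_1=\dots=a_{n-1}$, and $u$ can be normalized to have the stated form, with $U/|x'|$ smooth and positive away from the tip.

In Euclidean terms, the Laplace equation of $g_c$ reads
\[\dv\bigl((I+tB+O(t^2))\nabla u_i\bigr)=0,\qquad B=\nabla\ell\otimes\nabla\ell-\tfrac12|\nabla\ell|^2I.\]
Differentiating at $t=0$, we get $\Delta\dot u_i=-\dv(Be_i)$.
Here $\dot u_i$ is the sum of $\dot a_i\cdot x_i\log|x|$ and a function homogeneous of degree $1$.
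Multiply by $x_i$ and take the average over the unit sphere.
Since $\Delta(x_i\log|x|)=nx_i/|x|^2$, we obtain
\[\dot a_i=-\av\bigl[x_i\dv(Be_i)\bigr]=\av\bigl[B_{ii}-nx_i(Bx)_i\bigr].\]
Set $P=-x_n^2/2$.
On the unit sphere $\nabla\ell=x+\xi(\nabla P-Px)+O(\xi^2)$, and therefore
\begin{align*}
\dot a_i&=\tfrac1n-1+\xi\cdot\av\bigl[(n-2)(Px_i^2-x_i\partial_iP)-P\bigr]+O(\xi^2),\\
\dot a_n-\dot a_1&=\xi\cdot\frac{(n-2)(n+1)}{n(n+2)}+O(\xi^2).
\end{align*}
Since $n\ge3$, we can fix $\xi$ so that $\dot a_1<\dot a_n$ and $\dot a_1<-\frac12$.
Then $a<b$ and $a<\sqrt{1-t}$ for small $t$.

Finally, $\kappa\to1$ at the axis.
On the hyperplane $x_n=0$ the gradient of $U$ is radial, so there $\kappa=a/\sqrt{1-t}<1$.
\qeds

\parbf{Inserting the cone.}
Let $f\colon(M,g)\to(N,h)$ be the harmonic map.
By Sard's theorem, $df$ is invertible at some point $p$.
Choose normal coordinates $x$ at $p$ and a cutoff function $\chi$ in this chart that equals $1$ near $p$.
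For $\sigma\in[0,1]$, set
\[\Phi_\sigma=\chi\cdot\bigl(\sqrt{\ell^2+\sigma^2}+|x|^2\bigr),\qquad g_\sigma=g-t\cdot d\Phi_\sigma^2.\]
The functions $\Phi_\sigma$ are uniformly Lipschitz.
They are convex in a fixed neighborhood of $p$ and uniformly $C^2$-bounded outside it.
By (\ref{gauss}), if $t$ is small, then the smooth metrics $g_\sigma$ with $\sigma>0$ are all negatively curved and $C^0$-close to $g$.

Denote by $g_*$ the singular metric with $\sigma=0$.
Near $p$ we have $g_*=g_c+O(|x|)$, and the blow-ups of $g_*$ converge to $g_c$ smoothly away from the tip.

Let $B_r$ be the $g_c$-ball centered at the tip, and let $\|\cdot\|_r$ be the $L^2$-norm on $B_r$ for the normalized $g_c$-volume.
The next claim is a Campanato-type iteration.

\begin{thm}{Claim}\label{expand}
Let $0<\alpha\le1<m\le2$ and $0<\mu\le\alpha m$.
Assume $\mu$ lies at distance at least $\delta>0$ from all degrees.
Suppose a continuous $W^{1,2}$-map $F\colon B_{r_0}\to\RR^n$ satisfies $|F|\le K|x|^\alpha$, and all functions $K|F|^m\pm F^i$ are weakly $g_*$-subharmonic.

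Then there is a sum $P$ of homogeneous $g_c$-harmonic maps with degrees in $(0,\mu)$ such that
\[\|F-P\|_r\le Cr^\mu\qquad\text{and}\qquad\sup_{B_{r/2}}|\nu\circ F|\le C\cdot(\|\nu\circ P\|_r+r^\mu)\]
for $r\le r_0/2$ and any unit covector $\nu$.
The constant depends only on $g$, $K$, $r_0$ and $\delta$; in particular, it does not depend on $t$.
\end{thm}

\parit{Proof.}
Let $H\colon B_r\to\RR^n$ be $g_*$-harmonic with the same boundary values as $F$.
Apply the maximum principle to $K|F|^m\pm(F^i-H^i)$; we get
\begin{equation}\label{replace}
|F-H|\le Cr^{\alpha m}.
\end{equation}
Let $H'$ be $g_c$-harmonic on $B_{r/2}$ with the same boundary values as $H$.
The two metrics differ by $O(r)$.
So the energy estimate, together with the inequalities of Poincar\'e and Caccioppoli, gives
\[\|H-H'\|_{r/2}\le Cr\cdot\sup|H|\le Cr^{1+\alpha}\le Cr^\mu.\]
It follows that the orthogonal projection $H_r$ of $F$ to the $g_c$-harmonic maps in $L^2(B_r)$ satisfies $\|F-H_r\|_r\le Cr^\mu$ for $r\le r_0/2$.

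Homogeneous components of different degrees are orthogonal on every $B_r$.
Let $P_r$ be the part of $H_r$ of degree less than $\mu$, and set $e(r)=\|F-P_r\|_r$.
Since $H_r-P_r$ contains only degrees at least $\mu+\delta$,
\[e(r/2)\le\|F-P_r\|_{r/2}\le2^{-\mu-\delta}\cdot e(r)+Cr^\mu.\]
Hence $e(r)\le Cr^\mu$ and $\|P_{r/2}-P_r\|_{r/2}\le Cr^\mu$ along dyadic radii.
At each step, a coefficient of degree $a'<\mu$ changes by at most $Cr^{\mu-a'}$.
Summing, we get a limit $P$ that satisfies the first inequality.
It has no constant term since $F(0)=0$.

The second inequality follows from the first, from (\ref{replace}), and from the local bound $\sup_{B_{r/2}}|\nu\circ H|\le C\|\nu\circ H\|_r$.
\qeds

\section{Density}

\parit{Proof of the density theorem.}
Openness follows from \ref{stable}, since a uniform limit of monotone maps is monotone.
It remains to construct a fold.
We choose first $t$, then a parameter $s$ for the target, and finally $\sigma$.

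\parit{Step 1: the domain.}
By \ref{stable}, the harmonic maps $(M,g_\sigma)\to(N,h)$ converge to a map $F_*$ as $\sigma\to0$, and $F_*\to f$ uniformly as $t\to0$.
Set $q=F_*(p)$.

In a small chart near $f(p)$, the functions $K|y-q|^2\pm y_i$ are convex for a fixed large $K$.
Harmonic maps pull convex functions back to subharmonic ones.
Weak subharmonicity passes to the limit, because the maps converge weakly in $W^{1,2}$ and the metrics converge boundedly almost everywhere.
So \ref{expand} applies to $F_*-q$ with $\alpha=\frac34$, $m=2$ and $\mu=\frac32$:
\[\|F_*-q-A_*u-A_*'u_n\|_r\le Cr^{3/2},\]
where $A_*\colon\RR^{n-1}\to\RR^n$ is linear, $A_*'\in\RR^n$, and $C$ does not depend on $t$.

The matrices $(A_*,A_*')$ are bounded.
Passing to the limit in this inequality, we see that they converge to $df(p)$ as $t\to0$.
Fix a small $t$ such that $A_*$ is injective.

Choose coordinates $y$ centered at $q$ such that $A_*$ is the standard inclusion of $\RR^{n-1}$, and $\partial/\partial y_n$ is a unit normal to its image at $q$.
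Fix $\gamma\in(0,\frac12)$ so small that the numbers
\[m=1+2\gamma\qquad\text{and}\qquad\mu=a\cdot m\]
satisfy $a<\mu<b$.
Then
\begin{equation}\label{first}
\|F_*-A_*u\|_r\le Cr^\mu.
\end{equation}

\parit{Step 2: the target.}
Set
\[\psi_\sigma(y)=\bigl(\sqrt{|y|^2+\sigma^2}+\tfrac12y_n\bigr)^{1+\gamma}.\]
This function is homogeneous in $(y,\sigma)$, and its Euclidean Hessian in $y$ is positive definite for $(y,\sigma)\ne0$.
Choose a cutoff function $\chi'$ in the chart that equals $1$ near $q$.
For $z$ near $q$ and small $s>0$, set
\[\Psi(y)=\chi'(y)\cdot\psi_\sigma(y-z),\qquad h_{s,z,\sigma}=h-s\cdot d\Psi^2,\qquad R=\sqrt{|y-z|^2+\sigma^2}.\]
Near $q$ we have $|d\Psi|\le CR^\gamma$, and the eigenvalues of $D^2\Psi$ are comparable to $R^{\gamma-1}$.
By (\ref{christoffel}), the Christoffel symbols of $h_{s,z,\sigma}$ are $O(R^{m-2})$.
On the other hand, $D^2R^m\ge m(m-1)R^{m-2}$.

Therefore there are a small coordinate ball $W$ centered at $q$ and a constant $K$ such that the following holds on $W$, for $z\in W$ and small $s,\sigma>0$.
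\begin{itemize}
\item The function $\Psi$ is $h$-convex.
\item The functions $KR^m\pm y_i$ are $h_{s,z,\sigma}$-convex.
\end{itemize}
Let $z$ range over the closed concentric ball $Z$ of half the radius.
Then $\Psi$ is uniformly $C^2$-bounded outside $W$.
By (\ref{gauss}), for small $s$ the metrics $h_{s,z,\sigma}$ are negatively curved and $C^0$-close to $h$.

Let $f_{s,z,\sigma}\colon(M,g_\sigma)\to(N,h_{s,z,\sigma})$ be the harmonic map.
By \ref{stable}, it depends continuously on $z$, and it converges to $F_*$ as $(s,\sigma)\to0$, uniformly in $z$.
So for small $s$ and $\sigma$, Brouwer's theorem provides $z\in Z$ such that
\[f_{s,z,\sigma}(p)=z.\]
Keeping $s$ fixed, let $\sigma\to0$ along a sequence such that these maps converge.
Denote the limit by $F$, and from now on set $z=F(p)$.

The convergence is smooth near any point $x$ with $F(x)\ne z$.
Thus it is sufficient to show that, \textit{for small $s$, the Jacobian of $F$ takes both signs at such points arbitrarily close to $p$.}

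\parit{Step 3: the expansion.}
The functions $K|F-z|^m\pm F^i$ are weakly subharmonic on a ball $B_{r_0}$ that does not depend on $s$.
Suppose $|F-z|\le C|x|^\alpha$; by \ref{stable}, this holds for $\alpha=\frac34$.
By \ref{expand}, the exponent can be raised to $\min\{\alpha m,a\}$; if $\alpha m=a$, we first decrease $\alpha$ slightly.
After finitely many steps we reach $\alpha=a$.

One more application gives a linear map $A\colon\RR^{n-1}\to\RR^n$ such that
\[\|F-z-Au\|_r\le Cr^\mu,\]
with $C$ independent of $s$.
As $s\to0$ we have $F\to F_*$.
By (\ref{first}) and the inequality $\mu>a$, it follows that $A\to A_*$.
So $A$ is injective for small $s$, and there is a unit covector $\nu$ such that $\nu\circ A=0$ and $\nu\to dy_n$ as $s\to0$.
By \ref{expand} and Cheng's estimate,
\[|\nu(F-z)|\le C|x|^\mu\qquad\text{and}\qquad|dF|\le C|x|^{a-1}.\]

\parit{Step 4: the blow-up.}
For $\lambda\to0$ consider
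\[F_\lambda(x)=\lambda^{-a}\cdot(F(\lambda x)-z),\qquad v_\lambda(x)=\lambda^{-\mu}\cdot\nu(F(\lambda x)-z).\]
By Step 3, $F_\lambda\to Au$ locally uniformly away from the tip, and $|v_\lambda|\le C|x|^\mu$.
Off the axis $Au\ne0$.
So on compact sets off the axis, for small $\lambda$, the maps $F_\lambda$ are smooth and satisfy
\[\Delta F_\lambda^k=-\lambda^a\cdot\Gamma^k_{ij}(z+\lambda^aF_\lambda)\cdot\langle\nabla F_\lambda^i,\nabla F_\lambda^j\rangle.\]
Here we use the rescaled metric $g_*$ and the Christoffel symbols of $h_{s,z,0}$.
By (\ref{christoffel}), locally uniformly in $y\ne0$,
\[\lambda^{a(2-m)}\cdot\Gamma^k_{ij}(z+\lambda^ay)\to-s\cdot h^{kl}(z)\cdot\partial_l\psi_0(y)\cdot\partial_i\partial_j\psi_0(y).\]
By interior elliptic estimates, $F_\lambda\to Au$ in $C^1_{\mathrm{loc}}$ off the axis.
Along a subsequence, $v_\lambda$ converges in the same sense to a function $v$ such that $|v|\le C|x|^\mu$ and
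\begin{equation}\label{limit}
\Delta_{g_c}v=\sum_{i,j<n}Q_{ij}(u)\cdot\langle\nabla u_i,\nabla u_j\rangle_{g_c}
\end{equation}
off the axis.
Here
\[Q=s\cdot\bigl((\nu_kh^{kl}(z)\partial_l\psi_0)\circ A\bigr)\cdot D^2(\psi_0\circ A)\]
is a smooth field of quadratic forms on $\RR^{n-1}\setminus\{0\}$, homogeneous of degree $m-2$.
As $s\to0$,
\begin{equation}\label{Q}
\tfrac1s\cdot Q\to\tfrac{1+\gamma}2\cdot|y|^\gamma\cdot D^2|y|^{1+\gamma}.
\end{equation}

Note that \textit{$v$ is even in $x_n$.}
Indeed, the right-hand side of (\ref{limit}) is even, so the odd part of $v$ is harmonic off the axis.
It is locally bounded, and the axis has zero capacity since $n\ge3$; so it extends to a harmonic function on the cone.
It is bounded by $C|x|^\mu$ both at the tip and at infinity.
Since $\mu$ is not a degree, it vanishes.

Thus the Jacobian of $(u,v)$ is odd in $x_n$.
Choose a left inverse $\pi$ of $A$.
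The maps $(\pi\circ F_\lambda,v_\lambda)$ differ from $F$ by affine changes of coordinates, and they converge to $(u,v)$ in $C^1_{\mathrm{loc}}$ off the axis.
It remains to show that the Jacobian of $(u,v)$ does not vanish identically.

\parit{Step 5: full rank.}
Suppose it does.
Off the axis, $u=U\cdot\omega$ is a submersion onto $\RR^{n-1}\setminus\{0\}$.
Each fiber is an arc in a half-plane $\omega=\mathrm{const}$ that meets every ray from the tip in this half-plane once.
Therefore $v=V\circ u$ for a smooth function $V$.

Set $\Theta=D^2V-Q$.
Since $u$ is harmonic and
\[\langle\nabla u_i,\nabla u_j\rangle_{g_c}=|\nabla U|_{g_c}^2\cdot\omega_i\omega_j+\frac{U^2}{|x'|^2}\cdot(\delta_{ij}-\omega_i\omega_j),\]
equation (\ref{limit}) becomes
\[\kappa^2\cdot\Theta(\omega,\omega)+\bigl(\tr\Theta-\Theta(\omega,\omega)\bigr)=0.\]
Along a fiber $\Theta$ and $\omega$ are constant, while $\kappa$ takes all its values.
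By \ref{cone}(ii), we get $\Theta(\omega,\omega)=\tr\Theta=0$.

Let $\bar V(\rho)$ be the average of $V$ over the sphere $|y|=\rho$.
Let $Q_1$ and $Q_2$ be the averages of $Q(\omega,\omega)$ and $\tr Q-Q(\omega,\omega)$ over the unit sphere.
The two identities give
\[\bar V''=Q_1\cdot\rho^{m-2}\qquad\text{and}\qquad(n-2)\cdot\bar V'=Q_2\cdot\rho^{m-1}.\]
Hence $(n-2)\cdot Q_1=2\gamma\cdot Q_2$.
But by (\ref{Q}), $Q_2>0$ for small $s$, and $(n-2)\cdot Q_1/Q_2\to\gamma$ as $s\to0$ --- a contradiction.
\qeds

\section{Final remarks}

\parbf{On dimension two.}
Both constructions need a collapsed map of rank at least $2$.
In Section~\ref{sec:model} this appears as the condition $k\ne1$, and in the density theorem as the factors $n-2$.
Our maps obey the same maximum principle as the saddle maps of \cite{PS}, since the distance to a convex set pulls back to a subharmonic function.
So the passage from the maximum principle to monotonicity is special to surfaces.

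\parbf{On limits of diffeomorphisms.}
Apply the density theorem to the identity map of any closed negatively curved manifold of dimension $n\ge3$.
Keep $z$ and $\sigma$ fixed, and let $s$ and $t$ grow linearly from zero to their final values.
We get a path of pairs of negatively curved metrics, and the harmonic maps vary continuously in $C^1$.
At the first moment when the map is not a diffeomorphism, it is a harmonic limit of diffeomorphisms.
Such maps were found in high dimensions by Farrell and Ontaneda \cite{FO}, whose first-moment argument we have just repeated.

\parbf{On the density theorem.}
In the pinching theorem either one of the two metrics can be kept hyperbolic, while the proof of the density theorem changes both.
We do not know whether a $C^0$-small change of the target alone always suffices.

\begin{thebibliography}{99}

\bibitem{BH} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017).

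\bibitem{cheng} S. Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

\bibitem{FJO} F. T. Farrell, L. E. Jones and P. Ontaneda, \emph{Negative curvature and exotic topology}, Surv. Differ. Geom. 11 (2007).

\bibitem{FO} F. T. Farrell and P. Ontaneda, \emph{Harmonic cellular maps which are not diffeomorphisms}, Invent. Math. 158 (2004).

\bibitem{FOR} F. T. Farrell, P. Ontaneda and M. S. Raghunathan, \emph{Non-univalent harmonic maps homotopic to diffeomorphisms}, J. Differential Geom. 54 (2000).

\bibitem{hamilton} R. S. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.

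\bibitem{HW} R. Hardt and M. Wolf, \emph{Harmonic extensions of quasiconformal maps to hyperbolic space}, Indiana Univ. Math. J. 46 (1997).

\bibitem{hartman} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. 19 (1967).

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math. 28 (1979).

\bibitem{kuwert} E. Kuwert, \emph{Harmonic maps between flat surfaces with conical singularities}, Math. Z. 221 (1996).

\bibitem{laugesen} R. S. Laugesen, \emph{Injectivity can fail for higher-dimensional harmonic extensions}, Complex Variables Theory Appl. 28 (1996).

\bibitem{LM} M. Lemm and V. Markovic, \emph{Heat flows on hyperbolic spaces}, J. Differential Geom. 108 (2018).

\bibitem{M3} V. Markovic, \emph{Harmonic maps between 3-dimensional hyperbolic spaces}, Invent. Math. 199 (2015).

\bibitem{M2} V. Markovic, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017).

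\bibitem{PS} A. Petrunin and S. Stadler, \emph{Monotonicity of saddle maps}, Geom. Dedicata 198 (2019).

\bibitem{sampson} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{SY} R. Schoen and S. T. Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978).

\bibitem{whyburn} G. T. Whyburn, \emph{Analytic topology}, Amer. Math. Soc., 1942.

\bibitem{yau-max} S. T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{yau} S. T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.

\end{thebibliography}

\end{document}
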